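# The Universality Spectrum and the Tree Properties

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

It is shown in ZFC that if $T$ has SOP$_3$ (equivalently, SOP$_1$ or SOP$_2$), $\kappa$ and $\lambda$ are regular and $|T|+\kappa^{+6}\le\lambda<2^\kappa$, then $T$ has no universal model in $\lambda$. The only possible exceptions are the fixed points of the aleph function and their first six successors. Also, universality can detect simplicity. It is consistent that, for every countable complete $T$, the least size of a universal family in $\aleph_3$ is $1$ if $T$ is stable, $\aleph_4$ if $T$ is simple and unstable, and $2^{\aleph_3}=\aleph_5$ if $T$ is not simple.

## §1. Introduction

We ask where the universality problem divides the first order theories. This continues the work of Kojman and Shelah on the strict order property [KjSh 409] and on stable unsuperstable theories [KjSh 447].

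For a complete $T$ and $\lambda\ge|T|$, let $\mathrm{univ}(\lambda,T)$ be the least size of a family of models of $T$ of cardinality $\lambda$ such that every model of that cardinality embeds elementarily into one of them. Its value is $1$ exactly when there is a universal model, and under GCH this happens for all $\lambda>|T|$. When GCH fails, two questions arise. For which theories does cardinal arithmetic force $\mathrm{univ}(\lambda,T)$ to be large? Can $\mathrm{univ}(\lambda,T)$ separate a class such as the simple theories from all the others?

On the first question, non-existence in regular $\lambda$ with $\kappa^+<\lambda<2^\kappa$ was proved for the strict order property in [KjSh 409], for SOP$_4$ in [Sh 500], and for the olive property in [Sh 1029]. Shelah asked whether SOP$_3$, or something weaker, suffices when $\kappa\ll\lambda<2^\kappa$ ([Sh 1029], Question 0.6(1)).

On the second question, every simple theory consistently has a small universal family in $\mu^+<2^\mu$ [Sh 500]. So do some non-simple theories, including some with SOP$_3$ [Sh 457], [DjSh 614], so these results do not isolate simplicity. Above $\mu^+$ there are consistency results for graphs [Sh 175a] and for relational classes with higher amalgamation [Me]. Whether simplicity is the dividing line is raised in [Sh 1164], Question 0.1(2).

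In this paper we prove that SOP$_2$ suffices for non-existence in regular $\lambda$ with $\kappa^{+6}\le\lambda<2^\kappa$, apart from the exceptions named in the abstract (4.1 and 5.1). If the theory has the independence property, we get $\mathrm{univ}(\lambda,T)\ge2^\kappa$, also for singular $\lambda$. By [DjSh 692], [Mu] and [Ch], the properties SOP$_1$, SOP$_2$ and SOP$_3$ are equivalent, so this answers Shelah's question in these cardinals.

We also give a model of ZFC in which $\mathrm{univ}(\lambda,T)$ takes exactly three values, according as $T$ is stable, simple unstable, or not simple (4.2).

The first proof replaces the invariants of [KjSh 447], which are read along a chain of submodels, by invariants read across the successors of one node of a tree. The successors are located by a stabilization argument modelled on the proof of club guessing. That universality produces almost disjoint families is an observation of Shelah ([Sh 1164], 0.2).

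The second proof borrows three ideas: embedding along Baumgartner's almost disjoint sets [Sh 175a], deriving chain conditions from simplicity [Sh 93], [Sh 500], and destroying universality by Cohen forcing [KjSh 409]. For a consistent characterization of simplicity by saturated extensions, see [Sh 93] and [ShUl].

We do not settle whether the ZFC theorem holds for some non-simple theory without SOP$_1$. Nor do we obtain a single universal model for every simple theory.

The reader is assumed to know iterated forcing and the calculus of forking in simple theories.

## §2. Preliminaries and Setup

Theories are complete and have infinite models. Embeddings are elementary. We write $\kappa^{+\alpha}$ for the $\alpha$-th successor of $\kappa$, and $s\lhd t$ when $s$ is a proper initial segment of $t$.

**2.1 Definition:** Here $x$ and $y$ are finite tuples.

1. $T$ has the *tree property* if there are $\varphi(x,y)$, $m<\omega$ and $\langle a_s:s\in{}^{<\omega}\omega\rangle$ such that the formulas $\varphi(x,a_s)$ are consistent along each branch and $m$-inconsistent on the immediate successors of each node. Otherwise $T$ is *simple*.
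2. $T$ has *SOP$_2$* if there are $\varphi(x,y)$ and $\langle a_s:s\in{}^{<\omega}2\rangle$ such that the formulas $\varphi(x,a_s)$ are consistent along each branch and any two at incomparable nodes are contradictory.
3. $T$ has the *independence property* if some formula $\psi(x,y)$ realizes every bipartite graph in a model of $T$.

**2.2 Fact:**

1. ([Sh-c]) An unstable theory has the independence property or the strict order property. The strict order property and SOP$_2$ each imply the tree property, which implies instability. If $T$ is stable and $\lambda=\mathrm{cf}\,\lambda=\lambda^{|T|}$, then $T$ has a saturated, hence universal, model in $\lambda$.
2. ([KjSh 409]) If $T$ has the strict order property, $\kappa$ and $\lambda\geq|T|$ are regular and $\kappa^+<\lambda<2^\kappa$, then $T$ has no universal model in $\lambda$.
3. ([KP]) In a simple theory, non-forking $\downarrow$ has symmetry, transitivity, extension and finite character. The type of an element does not fork over some subset of its domain of size at most $|T|$.
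4. (The independence theorem, [KP]) Let $T$ be simple, $K$ a model, and $\langle B_j:j\in W\rangle$ independent over $K$. If $p_j\in S(KB_j)$ are non-forking extensions of one type over $K$, in any number of variables, then $\bigcup_jp_j$ is consistent and does not fork over $K$.

We need four combinatorial facts.

**2.3 Fact:** ([Sh 420], §1; see [KjSh 447], 2.6(2)) Let $\tau$ and $\sigma$ be regular and uncountable, with $\tau^+<\sigma$. There are $S\subseteq\sigma$ and clubs $c_\delta\subseteq\delta$ of order type $\tau$, for $\delta\in S$, such that:

1. every club of $\sigma$ includes some $c_\delta$;
2. for each $\alpha<\sigma$ there are fewer than $\sigma$ sets $c_\delta\cap\alpha$ with $\alpha$ a non-accumulation point of $c_\delta$.

The sets $D\subseteq S$ for which some club includes no $c_\delta$ with $\delta\in D$ form a proper $\sigma$-complete ideal $J$.

**2.4 Fact:** ([To]) If $\tau$ is the successor of a regular cardinal and $1\le\tau'\le\tau$, there is $c:[\tau]^2\to\tau'$ which takes every value on the pairs from any set of size $\tau$.

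**2.5 Fact:** Let $\kappa<\tau\le\lambda<\kappa^{+\kappa^+}$ be infinite cardinals. A set of size $\lambda$ has a family of at most $\lambda$ subsets, each of size at most $\tau$, such that every subset of size at most $\tau$ is covered by at most $\kappa$ members. We call such a family a *$\tau$-cover*.

*Proof:* Use induction on $\lambda$, the case $\lambda=\tau$ being trivial. For $\lambda>\tau$ take the union of $\tau$-covers of the ordinals in $[\tau,\lambda)$. If $\lambda$ is a successor cardinal, every subset of size at most $\tau$ is bounded. Otherwise $\mathrm{cf}\,\lambda\le\kappa$, and every subset is a union of at most $\kappa$ bounded ones. $\square_{2.5}$

**2.6 Fact:** ([Ba]) Assume GCH. Let $\mu$ be regular, $\lambda=\mu^{+n}$ with $2\le n<\omega$, and $\chi>\lambda$ regular. There is a cofinality preserving extension, with no new $\mu$-sequences of ordinals, in which $2^\lambda=\chi$ and there are sets $A_j\in[\lambda]^\lambda$, for $j<\chi$, whose pairwise intersections have size at most $\mu$.

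*Proof:* We recall Baumgartner's argument. Add $\chi$ Cohen subsets of $\lambda$. The branches of ${}^{<\lambda}2$ now give $\chi$ sets of size $\lambda$ with intersections of size less than $\lambda$.

For $\tau=\mu^{+(n-1)},\dots,\mu^+$ in turn, we have $\tau^{<\tau}=\tau$ and intersections of size at most $\tau$. Force with sequences $\langle p_j:j\in w\rangle$, where $w\in[\chi]^{<\tau}$ and $p_j\in[A_j]^{<\tau}$. An extension may enlarge $w$ and the $p_j$, but may not change $p_j\cap p_k$ for distinct $j,k\in w$. This forcing is ${<}\tau$-closed, and it shrinks the $A_j$ to sets of size $\lambda$ with intersections of size less than $\tau$.

It is also $\tau^+$-c.c. Given $\tau^+$ conditions, make the sets $w$ and $\bigcup_jp_j$ into $\Delta$-systems with roots $W$ and $R$. Let $F=R\cup\bigcup\{A_j\cap A_k:j\ne k\in W\}$, a set of size at most $\tau$. Two of the conditions have the same $\langle p_j\cap F:j\in W\rangle$, and their union extends both. All the forcings have size at most $\chi$, so $2^\lambda=\chi$. $\square_{2.6}$

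## §3. The Machinery

We begin with the tools for the ZFC theorem.

**3.1 Hypothesis** (for 3.2–3.5): $T$ has the independence property, and $\varphi$ witnesses that $T$ has SOP$_2$. The cardinal $\kappa$ is regular, $\kappa_n$ denotes $\kappa^{+n}$, and
$$|T|+\kappa_6\le\lambda<\kappa^{+\kappa^+}.$$
The family $\mathcal M$ is universal in $\lambda$, its members have universe $\lambda$, and $\rho=|\mathcal M|+\lambda<2^\kappa$.

**3.2 Lemma:** For $\tau\in\{\kappa_1,\kappa_3\}$ there are $\rho^+$ subsets of $\tau$, each of size $\tau$, whose pairwise intersections have size less than $\tau$.

*Proof:* Let $c:[\tau]^2\to\kappa$ be as in 2.4, let $\psi$ witness the independence property, and fix a $\tau$-cover of ${}^{<\omega}\lambda$. For $Y\subseteq\kappa$ take a model of cardinality $\lambda$ with tuples $a_\xi,b_\xi$ $(\xi<\tau)$ such that, for $\xi<\xi'$,
$$\psi(a_\xi,b_{\xi'})\iff c(\xi,\xi')\in Y.$$
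Embed it into some $M_Y\in\mathcal M$, and let $g_Y(\xi)$ be the image of $a_\xi b_\xi$. Since $\tau>\kappa$ is regular, some member $u_Y$ of the cover contains $g_Y(\xi)$ for $\tau$ many $\xi$.

There are $\rho^+$ sets $Y$ with the same $M_Y$ and the same $u_Y=u$. For these, consider the subsets $g_Y\cap(\tau\times u)$ of $\tau\times u$, a set of size $\tau$. If two of them share $\tau$ elements, then $g_Y$ and $g_{Y'}$ agree on a set of size $\tau$. The coloring $c$ takes every value on that set, so $Y=Y'$. $\square_{3.2}$

**3.3 Lemma:** There are functions $\ell_\zeta:\kappa_6\to\kappa_1$, for $\zeta<\kappa_3$, such that every subset of $\kappa_6$ of size at least $\kappa_2$ is mapped onto $\kappa_1$ by one of them.

*Proof:* By 3.2 take sets $X_\beta\subseteq\kappa_3$ $(\beta<\kappa_6)$ which are unbounded and have bounded intersections. Fix injections $e_\varepsilon:\varepsilon\to\kappa_2$ for $\varepsilon<\kappa_3$, and $c:[\kappa_2]^2\to\kappa_1$ as in 2.4. Our functions are
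$$\beta\mapsto c\bigl(\gamma,\ e_\varepsilon(\min(X_\beta\setminus\xi))\bigr)\qquad(\xi,\varepsilon<\kappa_3,\ \gamma<\kappa_2),$$
with value $0$ where this expression is undefined.

Let $|D|=\kappa_2$. For large enough $\xi$, the ordinals $\min(X_\beta\setminus\xi)$ with $\beta\in D$ are distinct. They are bounded by some $\varepsilon<\kappa_3$, and $e_\varepsilon$ maps them onto a set $B\subseteq\kappa_2$ of size $\kappa_2$. For some $\gamma\in B$, the function $c(\gamma,\cdot)$ takes every value on $B\setminus\{\gamma\}$. Otherwise $\kappa_2$ members of $B$ would omit the same value, against the choice of $c$. $\square_{3.3}$

Fix these $\ell_\zeta$, and fix $S$, $\langle c_\delta:\delta\in S\rangle$ and $J$ as in 2.3 for $\tau=\kappa_4$ and $\sigma=\kappa_6$. For $i<\kappa_4$, let $\eta_\delta(i)$ be the element of $c_\delta$ with index $i+1$. A *node* is a sequence of the form $\eta_\delta\restriction(i+1)$. By 2.3(2), fewer than $\kappa_6$ nodes have any given last value. For a node $s\lhd\eta_\delta$ put
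$$\ell_\zeta(\delta,s)=\ell_\zeta(\eta_\delta(\lg s)).$$

**3.4 Lemma:** If $D\subseteq S$, $D\notin J$ and $\varepsilon<\kappa_4$, then there are a node $s$ of length greater than $\varepsilon$, an index $\zeta<\kappa_3$, and $\delta_i\in D$ $(i<\kappa_1)$, such that $s\lhd\eta_{\delta_i}$ and $\ell_\zeta(\delta_i,s)=i$ for every $i$.

*Proof:* Let $\mathrm{suc}(s)=\{\eta_\delta(\lg s):\delta\in D,\ s\lhd\eta_\delta\}$. There is a club $E\subseteq\kappa_6$ with the following property: if $\beta\in E$, the last value of $s$ is below $\beta$, and $\mathrm{suc}(s)$ is bounded in $\kappa_6$, then $\mathrm{suc}(s)\subseteq\beta$.

Choose $\delta\in D$ with $c_\delta\subseteq E$, and let $s=\eta_\delta\restriction(\varepsilon+1)$. The ordinal $\eta_\delta(\lg s)$ lies in $E\cap\mathrm{suc}(s)$ and exceeds the last value of $s$. Hence $\mathrm{suc}(s)$ is unbounded. Now apply 3.3 to $\mathrm{suc}(s)$. $\square_{3.4}$

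**3.5 Lemma:** (the construction lemma) For every $Y\subseteq\kappa_1$ there is a model $N_Y$ of $T$ of cardinality $\lambda$, with tuples $a_{\zeta,s}$ and $d_{\zeta,\delta}$, such that the following hold for every embedding $h:N_Y\to M$, every $\zeta<\kappa_3$ and every $\delta\in S$.

1. If $s\lhd\eta_\delta$ and $\ell_\zeta(\delta,s)\in Y$, then $M\models\varphi(h(d_{\zeta,\delta}),h(a_{\zeta,s}))$.
2. For each tuple $z$ of $M$, at most one node $s\lhd\eta_\delta$ satisfies both $\ell_\zeta(\delta,s)\notin Y$ and $M\models\varphi(z,h(a_{\zeta,s}))$.

*Proof:* For each $\zeta$, order the nodes by
$$s<_\zeta t\iff s\lhd t\ \text{ and }\ \ell_\zeta(t(\lg s))\in Y.$$
This is a partial order in which the predecessors of each element form a chain. Every finite order of this kind embeds into ${}^{<\omega}2$, preserving order and incomparability. So, by SOP$_2$ and compactness, there are $a_{\zeta,s}$ such that the formulas $\varphi(x,a_{\zeta,s})$ are consistent along $<_\zeta$-chains and contradictory at $<_\zeta$-incomparable nodes.

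The nodes $s\lhd\eta_\delta$ with $\ell_\zeta(\delta,s)\in Y$ form a $<_\zeta$-chain. Let $d_{\zeta,\delta}$ realize the corresponding formulas, which gives (1). The nodes $s\lhd\eta_\delta$ with $\ell_\zeta(\delta,s)\notin Y$ are pairwise $<_\zeta$-incomparable, which gives (2). At most $\kappa_6\le\lambda$ tuples have been chosen. $\square_{3.5}$

We turn to the tools for the consistency theorem. In 3.6–3.11, $T$ is simple. Subscripts that are sets denote subfamilies, so $x_Y=\langle x_t:t\in Y\rangle$.

**3.6 Definition:** A *skeleton* is a set $X$ with a map $b:X\to\mathcal P(X)$ such that the relation $r\in b(t)$ is transitive and well founded. A set $Y\subseteq X$ is *closed* if $b(t)\subseteq Y$ for all $t\in Y$. A *system* on $X$ is a family $\langle x_t:t\in X\rangle$ of elements of the monster model such that
$$x_Y\downarrow_{x_{Y\cap Z}}x_Z\quad\text{for all closed }Y,Z.$$

**3.7 Lemma:**

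1. Let $<$ well order $X$ so that each $t$ comes after all members of $b(t)$. Then $x$ is a system iff $x_t\downarrow_{x_{b(t)}}\{x_r:r<t\}$ for all $t$.
2. If $X$ is the union of an increasing chain of closed sets, on each of which $x$ is a system, then $x$ is a system.
3. If $X=X_1\cup X_2$ with $X_1,X_2$ closed, $x$ is a system on each of them, and $x_{X_1}\downarrow_{x_{X_1\cap X_2}}x_{X_2}$, then $x$ is a system.

*Proof:* Part (2) follows from finite character, since a formula which forks over a set forks over its subsets.

For the forward direction of (1), take $Y=b(t)\cup\{t\}$ and $Z=\{r:r<t\}$. For the converse, use induction on initial segments, with (2) at limits. Let $Y',Z'$ be the parts of $Y,Z$ below $t$. If $t\in Y$, then $x_t\downarrow_{x_{Y'}}x_{Z'}$. By the induction hypothesis and transitivity, $x_{Y'}x_t\downarrow_{x_{Y'\cap Z'}}x_{Z'}$. If also $t\in Z$, move $x_t$ into the base. The case $t\in Z\setminus Y$ is symmetric.

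For (3), list $X_1\cap X_2$, then $X_1\setminus X_2$, then $X_2\setminus X_1$, and apply (1). If $t\in X_2\setminus X_1$ and $X'$ is the part of $X_2$ below $t$, then $x_t\downarrow_{x_{b(t)}}x_{X'}$ and $x_t\downarrow_{x_{X'}}x_{X_1}$. Transitivity gives what (1) requires. $\square_{3.7}$

In 3.8–3.11 assume that
$$|T|<\mu=\mu^{<\mu}<\lambda=\lambda^{<\mu},\qquad 2^\lambda=\chi,$$
and that $\langle A_j:j<\chi\rangle$ is as in 2.6.

List the models of $T$ of cardinality $\lambda$, up to isomorphism and with repetitions allowed, as $\langle N_j:j<\chi\rangle$, where $N_j$ has universe $A_j$. Fix Skolem functions, including constants, for each $N_j$. By induction on $\alpha\in A_j$, choose a closed set $b_j(\alpha)\subseteq A_j\cap\alpha$ of size at most $|T|$ such that $\alpha\downarrow_{b_j(\alpha)}A_j\cap\alpha$ in $N_j$. By 3.7(1), the elements of $N_j$ form a system on the skeleton $(A_j,b_j)$.

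Define *points* by induction on $\alpha<\lambda$. A point of *level* $\alpha$ and *tag* $\iota<\mu$ is a triple $t=(\alpha,\iota,B)$, where $B$ is a closed set of fewer than $\mu$ points of levels below $\alpha$. We put $b(t)=B$. The points form a skeleton of cardinality $\lambda$.

**3.8 Definition:** A condition of the forcing $Q_T$ is a triple $p=(X,\mathbf t,\langle h_j:j\in w\rangle)$ such that:

1. $X$ is a closed set of fewer than $\mu$ points, and $\mathbf t$ is the complete type of a system $\langle x_t:t\in X\rangle$;
2. $w\in[\chi]^{<\mu}$, and for $j\in w$, $h_j$ maps a closed subset of $A_j$ into $X$;
3. each $h_j(\alpha)$ has the form $(\alpha,\iota,h_j[b_j(\alpha)])$;
4. $\alpha\mapsto x_{h_j(\alpha)}$ is a partial elementary map on $N_j$.

Conditions are extended by inclusion in all components. A condition is *full* if each $\mathrm{dom}\,h_j$ is closed under the Skolem functions of $N_j$.

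**3.9 Lemma:** The union of a chain of fewer than $\mu$ conditions is a condition, and it is full if they are. Full conditions are dense. The forcing $Q_T$ adds a model of $T$ of cardinality $\lambda$ into which every $N_j$ embeds.

*Proof:* The first sentence follows from 3.7(2).

Given $p$ and $j$, let $Z\supseteq\mathrm{dom}\,h_j$ be a closed subset of $A_j$ of size less than $\mu$. Here $h_j=\emptyset$ if $j\notin w$. Choose a tag not occurring in $X$, and use it to extend $h_j$ to $h'_j$ on $Z$ according to 3.8(3). Then $h'_j[Z]$ is closed and meets $X$ exactly in $\mathrm{ran}\,h_j$. Put on $h'_j[Z]$ a copy of the system that $Z$ carries in $N_j$, independently from $x_X$ over $x_{\mathrm{ran}\,h_j}$. By 3.7(3) this gives an extension of $p$.

Hence full conditions are dense, and the generic $h_j$ are total. The generic type has at most $\lambda$ variables, so it is realized in a model of cardinality $\lambda$. $\square_{3.9}$

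**3.10 Definition:** For conditions $p,q$ put $R=X^p\cap X^q$, $W=w^p\cap w^q$, and $D_j=\mathrm{dom}\,h^p_j\cap\mathrm{dom}\,h_j^q$ for $j\in W$. We call $p$ and $q$ *twins* if:

(a) their types agree on $R$;

(b) for $j\in W$ and $\alpha\in D_j$, the points $h^p_j(\alpha)$ and $h^q_j(\alpha)$ have the same tag;

(c) for $j\in W$, no $\alpha\in(\mathrm{dom}\,h^p_j\cup\mathrm{dom}\,h^q_j)\setminus D_j$ is the level of a point of $R$, or belongs to $A_k$ for some $k\in W\setminus\{j\}$.

This definition does not mention $N_j$ or $b_j$. That will allow us to iterate.

**3.11 Lemma:** Full conditions which are twins are compatible.

*Proof:* For $j\in W$ let $P_j=\mathrm{ran}\,h_j^p$ and $P'_j=\mathrm{ran}\,h^q_j$. By (b) and induction on $\alpha$, the maps $h^p_j$ and $h^q_j$ agree on $D_j$. Let $R_j$ be the common image of $D_j$. By (c),
$$P_j\cap R=P'_j\cap R=R_j,\qquad P_j\cap P_k\subseteq R\quad(j\ne k\text{ in }W).$$

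By (a), we can realize the types of $p$ and $q$ by $x$ and $y$ with $x_R=y_R$. We can also choose a model $K\supseteq x_R$ such that each of $x$ and $y$ is independent from $K$ over $x_R$. Since $x$ and $y$ are systems, we obtain
$$x_{P_j}\downarrow_{x_{R_j}}K,\qquad y_{P'_j}\downarrow_{x_{R_j}}K,\qquad \langle x_{P_j}:j\in W\rangle\text{ is independent over }K.$$

Fix $j\in W$. By fullness $D_j\prec N_j$, so $x_{R_j}$ enumerates a model. Choose $y'$, indexed by $P'_j$, so that $(x_{P_j},y')$ has the type of $(\mathrm{dom}\,h^p_j,\mathrm{dom}\,h^q_j)$ in $N_j$. Since $N_j$ is a system, $y'\downarrow_{x_{R_j}}x_{P_j}$. Also $y'$ and $y_{P'_j}$ have the same type over $x_{R_j}$. The independence theorem over $x_{R_j}$ gives $y^j$ with
$$y^j\equiv_{x_{P_j}}y',\qquad y^j\equiv_Ky_{P'_j},\qquad y^j\downarrow_Kx_{P_j}.$$
By extension and transitivity, $y^j$ is the $P'_j$-part of some $z^j\equiv_Ky$ with $z^j\downarrow_Kx_{P_j}$.

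Now apply the independence theorem over $K$ to the types $\mathrm{tp}(z^j/Kx_{P_j})$, and then apply extension. We obtain $y^*\equiv_Ky$ which realizes all these types and satisfies $y^*\downarrow_Kx$. Then $y^*\downarrow_{x_R}x$, so $x\cup y^*$ is a system on $X^p\cup X^q$ by 3.7(3). For each $j\in W$, the map $h^p_j\cup h^q_j$ satisfies 3.8(4) with respect to this system. Thus we have a common extension of $p$ and $q$. $\square_{3.11}$

The last lemma shows that no forcing with this chain condition can do the same for a non-simple theory.

**3.12 Lemma:** In $V_0$ let $\theta=\mu^+=2^\mu$ and $\theta<\lambda=\lambda^\mu<\chi$. Let $V_1=V_0[G]$ be obtained by adding Cohen functions $f_\xi:\theta\to\theta$ $(\xi<\chi)$ with conditions of size less than $\theta$. If $T\in V_1$ is not simple and $|T|\le\lambda$, then $\mathrm{univ}(\lambda,T)\ge\chi$ in every $\mu^+$-c.c. extension of $V_1$.

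*Proof:* Work in $V_1$, where still $\lambda^\mu=\lambda$. Let $\mathbb B$ be a complete $\mu^+$-c.c. Boolean algebra, and let $\varphi$ witness the tree property. Suppose that $\lambda\le\rho<\chi$ and that $\dot M_i$ $(i<\rho)$ name models of $T$ with universe $\lambda$.

Let $\mathbb B_i$ be the complete subalgebra generated by the values $\|\dot M_i\models\varphi(c,a)\|$, for finite tuples $c,a$ from $\lambda$. By the chain condition $|\mathbb B_i|\le\lambda$, so we may identify $\mathbb B_i$ with an algebra on a subset of $\lambda$. The Cohen forcing is $\theta^+$-c.c. Hence these algebras, with their distinguished values, all lie in $V_0[G\restriction U]$ for some $U\subseteq\chi$ of size at most $\rho$.

Choose $U'\subseteq\chi\setminus U$ of size $\theta^+$. By compactness, some model $N\in V_1$ of cardinality $\lambda$ contains:

- a tree $\langle a_s:s\in{}^{<\theta}\theta\rangle$ witnessing the tree property of $\varphi$;
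- for each $\xi\in U'$, a tuple $d_\xi$ satisfying $\varphi(x,a_s)$ for all $s\lhd f_\xi$.

Suppose that $p$ forces $\dot h$ to embed $N$ into $\dot M_i$. Let $e(s,a)$ be the projection of $p\wedge\|\dot h(a_s)=a\|$ to $\mathbb B_i$. For each $s$, it is nonzero for at most $\mu$ tuples $a$. So $e$ is coded by a set of $\theta$ ordinals, and $e\in V_0[G\restriction U'']$ for some $U''$ of size at most $\theta$.

For a tuple $c$ and $s\in{}^{<\theta}\theta$ let
$$F_c(s)=\{\varepsilon<\theta:\ p\wedge\|\dot M_i\models\varphi(c,\dot h(a_{s^\frown\varepsilon}))\|\ne0\}.$$
By the defining property of the projection, $\varepsilon\in F_c(s)$ iff
$$e(s^\frown\varepsilon,a)\wedge\|\dot M_i\models\varphi(c,a)\|\ne0\quad\text{for some }a.$$
Hence $F_c\in V_0[G\restriction(U\cup U'')]$. Moreover, $p$ forces that $c$ satisfies only finitely many of the formulas $\varphi(x,\dot h(a_{s^\frown\varepsilon}))$, $\varepsilon<\theta$. So $|F_c(s)|\le\mu$ by the chain condition.

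Take $\xi\in U'\setminus U''$ and a possible value $c$ of $\dot h(d_\xi)$ below $p$. Then $f_\xi(\gamma)\in F_c(f_\xi\restriction\gamma)$ for every $\gamma<\theta$. This is impossible, since $f_\xi$ is Cohen generic over $V_0[G\restriction(U\cup U'')]$. $\square_{3.12}$

## §4. The Main Results

**4.1 Theorem:** Suppose that $T$ has SOP$_2$, $\kappa$ is regular, $|T|+\kappa^{+6}\le\lambda<\kappa^{+\kappa^+}$ and $\lambda<2^\kappa$.

1. If $T$ has the independence property, then $\mathrm{univ}(\lambda,T)\ge2^\kappa$.
2. If $\lambda$ is regular, then $T$ has no universal model in $\lambda$.

*Proof:* Part (2) follows from (1) and 2.2(1),(2). Suppose that (1) fails, so that 3.1 holds for some $\mathcal M$. Fix:

- a family $\mathcal Y$ of $\rho^+$ subsets of $\kappa_1$ as in 3.2;
- a $\kappa_3$-cover $\mathcal U$ of ${}^{<\omega}\lambda$;
- a $\kappa_1$-cover $\mathcal G$ of $\mathcal U\times\kappa_1$.

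Say that $u\in\mathcal U$ *meets* $a$ in $M$ if $M\models\varphi(z,a)$ for some $z\in u$. For $A\subseteq\mathcal U\times\kappa_1$ let
$$Z(A,M,a)=\{i<\kappa_1:\text{ for some }u,\ (u,i)\in A\text{ and }u\text{ meets }a\text{ in }M\}.$$

*Choosing the models.* By induction on $k<\kappa_2$ we choose $Y_k\in\mathcal Y$, $M_k\in\mathcal M$, and an embedding into $M_k$ of the model $N_{Y_k}$ from 3.5. Write $a^k_{\zeta,s}$ and $d^k_{\zeta,\delta}$ for the images of its distinguished tuples.

At stage $k$, for $A\in\mathcal G$, $\zeta<\kappa_3$ and a node $s$, define
$$A^k_{\zeta,s}=\{(u,i)\in A:\text{ for all }k'<k,\text{ if }u\text{ meets }a^{k'}_{\zeta,s}\text{ in }M_{k'}\text{ then }i\in Y_{k'}\}.$$
As $A,\zeta,s$, $M\in\mathcal M$ and $a\in{}^{<\omega}\lambda$ vary, we get at most $\rho$ sets $Z(A^k_{\zeta,s},M,a)$. Each of them which has size $\kappa_1$ is included in at most one member of $\mathcal Y$. So we can choose $Y_k\in\mathcal Y$ such that

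$(*)$ $\quad Y_k$ includes no set $Z(A^k_{\zeta,s},M,a)$ of size $\kappa_1$.

Then choose $M_k$ and the embedding by universality.

*Finding one node for all stages.* For $\delta\in S$, choose $\mathcal U_\delta\subseteq\mathcal U$ of size at most $\kappa$ whose union contains all the tuples $d^k_{\zeta,\delta}$, for $k<\kappa_2$ and $\zeta<\kappa_3$. There are at most $\kappa_3$ triples $(z,k,\zeta)$ with $z\in\bigcup\mathcal U_\delta$. By 3.5(2), each triple has at most one exceptional node below $\eta_\delta$. Let $\varepsilon_\delta<\kappa_4$ bound the lengths of these nodes. Together with 3.5(1), this shows that for all $k,\zeta$ and all nodes $s\lhd\eta_\delta$ longer than $\varepsilon_\delta$,

$(**)$ $\quad\ell_\zeta(\delta,s)\in Y_k$ iff some $u\in\mathcal U_\delta$ meets $a^k_{\zeta,s}$ in $M_k$.

Since $J$ is $\kappa_6$-complete, $\varepsilon_\delta$ has a constant value $\varepsilon$ on a set $D\notin J$. Take $s$, $\zeta$ and $\langle\delta_i:i<\kappa_1\rangle$ from 3.4. The set
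$$H=\{(u,i):i<\kappa_1,\ u\in\mathcal U_{\delta_i}\}$$
is covered by a family $\mathcal A\subseteq\mathcal G$ of size at most $\kappa$. Since $\ell_\zeta(\delta_i,s)=i$, $(**)$ gives $A\cap H\subseteq A^k_{\zeta,s}$ for all $A\in\mathcal A$ and all $k$.

*Stabilization.* For $A\in\mathcal A$, the sets $A^k_{\zeta,s}$ $(k<\kappa_2)$ form a decreasing sequence of subsets of a set of size at most $\kappa_1$. So they are eventually constant. Fix $k$ such that $A^{k+1}_{\zeta,s}=A^k_{\zeta,s}$ for every $A\in\mathcal A$, and put
$$Z_A=Z(A^k_{\zeta,s},M_k,a^k_{\zeta,s}).$$
The equality $A^{k+1}_{\zeta,s}=A^k_{\zeta,s}$ says that $Z_A\subseteq Y_k$.

Conversely, let $i\in Y_k$. By $(**)$, some $u\in\mathcal U_{\delta_i}$ meets $a^k_{\zeta,s}$ in $M_k$. The pair $(u,i)$ belongs to $A\cap H$ for some $A\in\mathcal A$, and then $i\in Z_A$. Thus $Y_k$ is the union of the at most $\kappa$ sets $Z_A$. One of them has size $\kappa_1$, contradicting $(*)$. $\square_{4.1}$

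**4.2 Theorem:** Assume GCH. Let $\mu$ be regular and uncountable, let $\lambda=\mu^{+n}$ with $2\le n<\omega$, and let $\nu,\chi$ be regular with $\lambda<\nu<\chi$. There is a cofinality preserving extension, with no new sequences of ordinals of length less than $\mu$, in which $2^{\mu^+}=2^\lambda=\chi$ and, for every $T$ with $|T|<\mu$,
$$\mathrm{univ}(\lambda,T)=\begin{cases}1&\text{if }T\text{ is stable},\\ \nu&\text{if }T\text{ is simple and unstable},\\ 2^\lambda&\text{if }T\text{ is not simple}.\end{cases}$$

*Proof:* Let $V_0$ be given by 2.6, put $\theta=\mu^+$, and form $V_1$ as in 3.12. In $V_1$ we have $\mu^{<\mu}=\mu$, $\lambda^\mu=\lambda$ and $2^\theta=2^\lambda=\chi$, and the sets $A_j$ are still as in 2.6.

*The iteration.* Let $C$ be the forcing of partial functions from $\theta\times\theta$ to $2$ of size less than $\mu$. Call all its conditions full, and call two of them twins if they agree on their common domain.

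Up to renaming, there are at most $\mu$ theories of size less than $\mu$. Over $V_1$, define an iteration $\langle\mathbb P_\zeta:\zeta\le\nu\rangle$ with supports of size less than $\mu$. Each step is either $C$, or $Q_T$ as computed at that stage, for a simple $T$ with $|T|<\mu$. Let $C$ and each such $T$ occur cofinally often.

The iteration is ${<}\mu$-closed. So it adds no new theories of size less than $\mu$ (up to renaming), no new points, and no new types in fewer than $\mu$ variables. In particular, the conditions of each step are objects of $V_1$.

Call $p\in\mathbb P_\zeta$ *decided* if each coordinate $p(\xi)$ in its support is a specified object of $V_1$ which $p\restriction\xi$ forces to be a full condition. Decided conditions are dense. To see this, run through the support of a given condition. At $\xi$, extend the part below $\xi$ so as to decide a full extension of the $\xi$-th coordinate, and replace that coordinate by it. Repeat this $\omega$ times. At each coordinate take the union of the objects decided there.

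**Claim:** Among any $\mu^+$ decided conditions there are $\mu^+$ such that any two are twins at every common coordinate.

Indeed, attach to a condition its support and, separately for each coordinate, the sets $X$, $w$ and $\{(j,\alpha):\alpha\in\mathrm{dom}\,h_j\}$, or the domain of the partial function at a $C$-coordinate. Since $\mu^{<\mu}=\mu$, we may assume that all these form one $\Delta$-system. At a common coordinate, the sets $R,W,D_j$ of 3.10 are then the same for all pairs.

There are at most $\mu$ possibilities for the types, tags and function values on the root. So we may assume that (a) and (b) hold, and that the $C$-coordinates agree. A violation of (c) involves an ordinal which is the level of a point of $R$, or lies in $A_j\cap A_k$ for distinct $j,k\in W$. There are at most $\mu$ such ordinals. Since the parts outside the root are disjoint, discarding at most $\mu$ conditions secures (c). This proves the claim.

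If $p,q$ are two conditions as in the claim, then

$(\dagger)$ $\quad$ for every $\xi$, each common extension of $p\restriction\xi$ and $q\restriction\xi$ is the restriction of a common extension of $p$ and $q$.

The extension is defined by induction on the coordinates from $\xi$ on. At a common coordinate, use a name for a common extension of the two twins, which exists by 3.11 (trivially for $C$).

Thus, by induction on $\zeta$, $\mathbb P_\zeta$ is $\mu^+$-c.c. and has a dense subset of size at most $\chi$. So cofinalities are preserved, $2^\lambda=\chi$ at every stage, and the assumptions of 3.8 hold whenever they are needed. We now compute $\mathrm{univ}(\lambda,T)$ in the final model.

*Stable and non-simple theories.* If $T$ is stable, the value is $1$ by 2.2(1), since $\lambda^{|T|}=\lambda$. If $T$ is not simple, the value is at least $\chi$ by 3.12, and it is always at most $2^\lambda$.

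*Simple theories: the upper bound.* By the chain condition, every model of $T$ with universe $\lambda$ appears at some stage below $\nu$. By 3.9 it embeds into the model added at any later $Q_T$-stage. So $\mathrm{univ}(\lambda,T)\le\nu$.

*Simple unstable theories: the lower bound.* By 2.2(1), some $\psi$ witnesses the independence property. A family of fewer than $\nu$ models with universe $\lambda$ appears before some $C$-stage $\zeta$. Let $g:\theta\times\theta\to2$ be the function added at that stage. Take a model $N$ of cardinality $\lambda$ with tuples $a_\xi,b_\xi$ $(\xi<\theta)$ such that
$$N\models\psi(a_\xi,b_{\xi'})\iff g(\xi,\xi')=1.$$

Suppose that $p$ forces $\dot h$ to embed $\dot N$ into $\dot M$, where $\dot M$ is a $\mathbb P_\zeta$-name. Choose decided extensions $p_\xi$ of $p$ which decide the values $a'_\xi,b'_\xi$ of $\dot h(a_\xi),\dot h(b_\xi)$. Thin them out by the claim.

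Among the remaining indices there are $\xi\ne\xi'$ such that $(\xi,\xi')$ is in the domain of neither $p_\xi(\zeta)$ nor $p_{\xi'}(\zeta)$. To find them, fix $\mu$ indices, and choose a new index $\xi'$ which is mentioned in none of their $\zeta$-th coordinates. Then choose $\xi$ among the $\mu$ indices so that it is not mentioned in $p_{\xi'}(\zeta)$.

Take a common extension of $p_\xi\restriction\zeta$ and $p_{\xi'}\restriction\zeta$ which decides whether $\dot M\models\psi(a'_\xi,b'_{\xi'})$. At coordinate $\zeta$, take the union of the two functions and give $(\xi,\xi')$ the opposite truth value. By $(\dagger)$ this continues to a common extension of $p_\xi$ and $p_{\xi'}$. That condition forces that $\dot h$ is not an embedding, a contradiction. Hence $\mathrm{univ}(\lambda,T)\ge\nu$. $\square_{4.2}$

**4.3 Corollary:** If ZFC is consistent, then so is ZFC + CH together with the following statement. A countable theory is simple iff it has a model of cardinality $\aleph_4$ into which all its models of cardinality $\aleph_3$ embed.

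*Proof:* Apply 4.2 with $\mu=\aleph_1$, $\lambda=\aleph_3$, $\nu=\aleph_4$ and $\chi=\aleph_5$. A universal family of size at most $\aleph_4$ embeds jointly into one model of cardinality $\aleph_4$. Conversely, a model as in the statement is the union of an elementary chain of $\aleph_4$ models of cardinality $\aleph_3$, and this chain is a universal family. $\square_{4.3}$

## §5. Generalizations

The restriction $\lambda<\kappa^{+\kappa^+}$ in 4.1 can almost always be removed by enlarging $\kappa$.

**5.1 Theorem:** Suppose that $T$ has SOP$_2$, $\kappa$ is regular and $|T|+\kappa^{+6}\le\lambda<2^\kappa$. Suppose also that $\lambda$ is not of the form $\xi^{+n}$ with $\xi=\aleph_\xi$ and $0\le n\le6$. Then both conclusions of 4.1 hold.

*Proof:* It is enough to find a regular $\kappa'\ge\kappa$ with $(\kappa')^{+6}\le\lambda<(\kappa')^{+(\kappa')^+}$, since $2^{\kappa'}\ge2^\kappa$. If $\lambda<\kappa^{+\omega}$, take $\kappa'=\kappa$. Otherwise $\lambda=\aleph_{\beta+n}$, where $\beta$ is a limit ordinal and $\aleph_\beta>\kappa$. If $n\ge7$, take $\kappa'=\aleph_{\beta+n-6}$. If $n\le6$, then $\beta<\aleph_\beta$ by assumption, and we take $\kappa'=(\kappa+|\beta|)^+$. $\square_{5.1}$

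**5.2 Remark:** Take $n\ge7$ in 4.2 and put $\kappa=\mu^+$. The cardinal hypotheses of 4.1 then hold in the extension, but $\mathrm{univ}(\lambda,T)<2^\kappa$ for every simple $T$ with $|T|<\mu$. So the bound in 4.1(1) cannot be proved from the independence property alone, nor for any such simple theory. Among theories of size less than $\mu$, the ones left undecided for this ZFC bound are the non-simple theories without SOP$_1$.
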